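\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\Ql}{\overline{\mathbb{Q}}_\ell}
\newcommand{\cF}{\mathcal{F}}\newcommand{\cG}{\mathcal{G}}\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}\newcommand{\cM}{\mathcal{M}}\newcommand{\cV}{\mathcal{V}}
\newcommand{\cA}{\mathcal{A}}\newcommand{\cT}{\mathcal{T}}\newcommand{\cU}{\mathcal{U}}
\newcommand{\cO}{\mathcal{O}}\newcommand{\cE}{\mathcal{E}}
\newcommand{\fg}{\mathfrak{g}}\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fk}{\mathfrak{k}}\newcommand{\fc}{\mathfrak{c}}
\newcommand{\bH}{\mathbf{H}}\newcommand{\bB}{\mathbf{B}}\newcommand{\uH}{\textup{H}}
\newcommand{\tw}[1]{\langle #1\rangle}\newcommand{\st}{\textup{st}}
\newcommand{\Wedge}{{\textstyle\bigwedge}}
\DeclareMathOperator{\IC}{IC}\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Bun}{Bun}\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\Ad}{Ad}\DeclareMathOperator{\rk}{rk}
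\swapnumbers
\theoremstyle{plain}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem*{tha}{Theorem A}\newtheorem*{thb}{Theorem B}
\newtheorem*{thc}{Theorem C}\newtheorem*{cod}{Corollary D}
\theoremstyle{definition}
\newtheorem{defn}[subsubsection]{Definition}
\newtheorem{cons}[subsubsection]{Construction}
\numberwithin{equation}{section}

\title[Global Springer theory with coefficients]{Global Springer Theory with Coefficients:\\ Supports, endoscopy and Langlands duality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute the direct image under the Hitchin fibration of an arbitrary pure equivariant complex on a jet space of the Lie algebra, over open subsets of the base that contain any prescribed local singularity. The summands are explicit intersection complexes which depend only on the Weyl groups of endoscopic groups. We deduce a decomposition of the cohomology of affine Springer fibers with such coefficients. This expresses the $\kappa$-orbital integrals of every test function through one canonical family of functions, and extends the geometric stabilization theorems of Ng\^o and Yun to arbitrary depth and to ramified endoscopic groups.
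\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Ng\^o \cite{N} proved the Fundamental Lemma by decomposing the direct image of the constant sheaf under the Hitchin fibration. Yun \cite{Y} placed the Springer sheaf at one point of the curve. He obtained a support theorem, an endoscopic decomposition, and a comparison of Langlands dual groups. In harmonic analysis, these two choices of coefficients correspond to the unit and to the Deligne--Lusztig functions.

Endoscopy, however, concerns all test functions. Waldspurger \cite{Wa} deduced their transfer from the Fundamental Lemma by Fourier analysis, without describing the orbital integrals being transferred. This paper gives a geometric description of them.

Let $k$ be a finite field of characteristic $p$ and let $F=k(\!(t)\!)$. Let $G$ be a quasi-split reductive group over $F$ with anisotropic center, for example a semisimple one. We assume that $p$ exceeds twice the Coxeter number, and that all groups considered split over a Galois extension of degree prime to $p$. Let $K$ be the standard special parahoric subgroup, $\fk$ its Lie algebra, and $\chi:\fk\to C$ the map to the arc space of $\ft/W$.

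A {\em test complex} is a $K$-equivariant mixed $\Ql$-complex $\cF$ on some $\fk/t^n\fk$. ``Pure'' will mean pure of weight zero. Let $H$ be an elliptic endoscopic group attached to a character $\kappa$. It may be ramified, and $H=G$, $\kappa=1$ is allowed. We have a map $\nu:C_H\to C$. For $a\in C_H$, let $d_G(a)$ and $d_H(a)$ be the valuations of the two discriminants, and put $r=(d_G-d_H)/2$.

If $d_G(a)<\infty$, let $\bH_a(\cF)_\kappa$ be the $\kappa$-part of the cohomology, with coefficients in $\cF$, of the affine Springer fiber of $\nu(a)$ modulo a lattice. Its Frobenius trace is the $\kappa$-orbital integral of the trace function of $\cF$. We write $\tw{e}=[-2e](-e)$. The sign $\simeq$ means an isomorphism of graded Frobenius modules after semisimplification.

\subsection{Main results}

\subsubsection{The Support Theorem}
A {\em stratum} is an irreducible closed subset $S\subset C_H$ defined by conditions on a finite jet. We write $d_G(S)$ and $r(S)$ for generic values. In Def.~\ref{d:mult} we attach to $\cF$ a graded local system $m_S(\cF)$ on a dense open subset of $S$. It is the image of a local intersection form.

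Choose a global model (Sec.~\ref{ss:model}): a curve $X$ with completion $F$ at a point $x$, a divisor $D$, and auxiliary conditions at other points. Let $\cA$ be the Hitchin base of $H$, and let $\cA_S\subset\cA$ be the locus where the germ at $x$ lies in $S$. A dense open subset of $\cA_S$ carries the local system $\cV$ given by the first cohomology of the abelian part of the Prym variety. Put $\Wedge\cV=\bigoplus_i\Wedge^i\cV[-i]$. We normalize $\IC$ so that it extends its argument without a shift.

\begin{tha}[the Support Theorem]
Let $\cF$ be a pure test complex, let $d\geq0$, and let $\deg D$ be large. Over the open set $U_d\subset\cA$ of \eqref{eq:U}, the $\kappa$-part $\cK(\cF)$ of the Hitchin complex with coefficients in $\cF$ is geometrically isomorphic to the finite sum
\[
E\otimes\bigoplus_{d_G(S)\leq d}\IC\big(\cA_S,\,m_S(\cF)\otimes\Wedge\cV\big)\tw{\rho-r(S)}.
\]
Here the graded Frobenius module $E$ and the number $\rho$ depend only on the model. Each $m_S(\cF)$ is pure, and over $k$ the two sides have the same semisimplified perverse cohomology.
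\end{tha}

The set $U_d$ contains every point with $d_G\leq d$ at $x$ that meets the discriminant transversally away from the marked points. In the cases treated by Ng\^o and Yun, no support imposes a condition at $x$. For general $\cF$ every stratum can occur.

\subsubsection{Basic modules}
The second result says that the stalks of these intersection complexes are local invariants.

\begin{thb}
Let $S\subset C_H$ be a stratum and $\cL$ a pure graded semisimple local system on a dense open subset of $S$. Let $k'/k$ be finite, and let $a\in C_H(k')$ have $d_H(a)<\infty$. There is a graded Frobenius module $\bB_{S,\cL}(a)$, unique up to $\simeq$, with the following property. For every model with $\deg D$ large, and every transversal point $\tilde a\in\cA(k'')$, $k''\supset k'$, whose germ at $x$ is close enough to $a$,
\[
\IC(\cA_S,\cL\otimes\Wedge\cV)_{\tilde a}\simeq\bB_{S,\cL}(a)\otimes\Wedge\cV_{\tilde a}.
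\]
\end{thb}

We call $\bB_{S,\cL}$ a {\em basic module}. It vanishes off $S$ and equals $\cL_a$ at a general point of $S$. The left side involves only the reflection representation of $W_H$ and its Galois twist. Hence basic modules do not otherwise depend on the group.

\subsubsection{The Endoscopic Decomposition Theorem}

\begin{thc}
Let $\cF$ be a pure test complex. For every $a\in C_H(k')$ with $d_G(a)<\infty$,
\[
\bH_a(\cF)_\kappa\simeq\bigoplus_S\bB_{S,m_S(\cF)}(a)\tw{r(a)-r(S)}.
\]
For each $d$, only finitely many $S$ with $d_G(S)\leq d$ have $m_S(\cF)\neq0$. If $G$ is unramified, only finitely many $S$ have $m_S(\cF)\neq0$.
\end{thc}

\subsubsection{Transfer and Langlands duality}
Put $r_0=r(C_H)$, and write $\st$ for $\kappa=1$.

\begin{cod}
Let $G$ be unramified and let $\cF$ be a pure test complex.
\begin{enumerate}
\item There is a pure test complex $\cF^H$ for $H$ such that, for all $a$ and after semisimplification, $\bH_a(\cF)_\kappa$ is a direct summand of $\bH_a(\cF^H)_{\st}\tw{r(a)-r_0}$.
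\item For any pure $\cF^H$, these two modules have equal Frobenius traces for all $k'$ and $a$ if and only if $m_S(\cF)\cong m_S(\cF^H)\tw{r(S)-r_0}$ for all $S$. In that case they agree in each cohomological degree.
\item If $G$ is semisimple, then $G$ and its Langlands dual $G^\vee$ have the same basic modules. Statements (1) and (2) hold with $G^\vee$ in place of $H$, $\kappa=1$ and $r=0$.
\end{enumerate}
\end{cod}

\subsection{Applications}
After scaling and averaging over $K(k)$, any $f\in C_c^\infty(\fg(F))$ is a linear combination of trace functions of pure test complexes. For unramified $G$, Th.~C therefore writes the $\kappa$-orbital integrals of $f$ as a finite combination of the traces of basic modules of $H$, times $|k|^{r(a)}$. For pure $\cF$ the expansion has no cancellation. As $k'$ varies, the traces attached to distinct irreducible pairs $(S,\cL)$ are linearly independent, and each pair occurs, up to shift and twist, in a stable orbital integral of $H$.

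General orbital integrals have no elementary formula \cite{Ha}, although Tsai \cite{T} computes them recursively from point counts. Here their singularities are identified with those of intersection complexes built from the Weyl group discriminant.

We do not prove that a single basic module has the trace of a stable orbital integral. For this reason Cor.~D(1) gives transfer only up to a direct summand, and it does not reprove Waldspurger's theorem. Also, a general test complex has no Weyl group action, so we give no analogue of the equivariance and Chern class statements in \cite{Y}.

\subsection{Organization of the paper and remarks on the proofs}
Sec.~\ref{s:local} contains the local constructions, and Sec.~\ref{s:global} the global geometry. The latter adapts \cite{N}: the product formula and the splitting of the abelian part over a finite field are Ng\^o's ideas.

In Sec.~\ref{s:supp} we prove Th.~A. Ng\^o's inequality does not determine the supports, because the coefficients are arbitrary at $x$. We first confine the germ at $x$ to a small ball. There the contribution of $x$ is a constant tensor factor, and a variant of his duality argument cancels it. The multiplicities are then read off from intersection forms, as in de Cataldo--Migliorini \cite{dCM}. The $\kappa$-part is defined using Yun's lattice action.

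In Sec.~\ref{s:endo} we prove Th.~B by inverting Th.~A for $H$, and deduce the remaining results. Sec.~\ref{s:ex} treats an example.

Geometric forms of the Fundamental Lemma go back to Goresky--Kottwitz--MacPherson \cite{GKM1}. Wang \cite{Wg} treats Satake sheaves on multiplicative Hitchin fibrations. Bouthier--Kazhdan--Varshavsky \cite{BKV} construct perverse sheaves on the loop Lie algebra itself; we use only finite-dimensional spaces.

\section{Test complexes and affine Springer fibers}\label{s:local}

\subsection{Notation}
Describe $G$ by a pinned split group $G_0\supset T_0$ over $k$ and a pinned action of $\Theta=\textup{Gal}(F'/F)$, where $p\nmid|\Theta|$. Let $\Phi$ be the root system and $V=\mathbb{X}_*(T_0)\otimes\Ql$. The group $\Theta$ acts linearly on $\fc_0=\ft_0/W$ in suitable homogeneous coordinates.

The $k$-schemes $C$ and $\fk$ parametrize the $\Theta$-invariant $\cO_{F'}$-points of $\fc_0$ and $\fg_0$. The group $K$ is the neutral component of the corresponding scheme for $G_0$. An object has {\em level $n$} if it is pulled back from the reduction modulo $t^n$. All sheaves below have finite level. Fix a $\Theta$-equivariant Kostant section $\epsilon:C\to\fk$. The map $K\times C\to\fk$ is smooth at each level, since $G_0\times\fc_0\to\fg_0$ is smooth and $p\nmid|\Theta|$.

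An endoscopic datum consists of a character $\kappa$ of $\mathbb{X}_*(T_0)$ and a section $\Theta\to W\rtimes\Theta$. The image of the section must fix $\kappa$ and preserve the positive roots in $\Phi_H=\{\alpha\mid\kappa(\alpha^\vee)=1\}$. This defines $H$. Ellipticity means that $H$ has anisotropic center, so $\kappa$ has finite order. The quotient of the two discriminants is, up to sign, the square of a $\Theta$-semi-invariant function. Hence the values of $r$ differ by integers.

\subsection{Cohomology with coefficients}\label{ss:coh}
For $a\in C(k')$ with $d_G(a)<\infty$, let $T_a$ be the centralizer of $\epsilon(a)$, and let
\[
Y_a=\{g\in LG/K\mid\Ad(g^{-1})\epsilon(a)\in\fk\}_{\textup{red}}.
\]
A lattice $\Lambda\subset LT_a$, of finite index in $\pi_0(LT_a)$, acts freely on $Y_a$ with proper quotient. This is \cite{KL} for split groups, and follows in general by taking fixed points of inertia.

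A test complex pulls back along $Y_a\to[\fk/K]$ to an $LT_a$-equivariant complex. For a finite order character $\kappa$ of $\pi_0(LT_a)$, choose $\Lambda\subset\ker\kappa$ and put
\[
\bH_a(\cF)_\kappa=\uH^*\big((Y_a/\Lambda)_{\bar k},\cF\big)_\kappa .
\]
This is independent of $\Lambda$. A point $a\in C_H$ determines such a character for $\nu(a)$, and we omit $\nu$ from the notation.

The count in \cite[\S15]{GKM1} and \cite[\S8.2]{N}, with the trace formula applied to $\cF$, identifies the alternating Frobenius trace with the $\kappa$-orbital integral. The base point is $\epsilon(a)$, and the parahoric subgroups of $G$ and $T_a$ have volume one.

For unramified groups and constant coefficients we use three results of \cite{N}. Let $c(a)$ be the codimension in $V$ of the invariants of the inertia group of $T_a$, and put $\delta_G=(d_G-c)/2$.
\begin{enumerate}
\item[(N1)] We have $\dim Y_a=\delta_G(a)$ (\cite{B}, \cite[\S3.7]{N}).
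\item[(N2)] The module $\bH_a(\Ql)_\kappa$ vanishes unless inertia acts through the Weyl group of $\{\alpha\mid\kappa(\alpha^\vee)=1\}$. In that case its part of degree $2\delta_G(a)$ is a pure line. Indeed, the arc group $L^+J_a$ of the regular centralizer acts trivially on $Y_a$, and the condition says that $\kappa$ is trivial on it \cite[\S3.9]{N}. Outside a subset of smaller dimension, $Y_a$ is a torsor under $LT_a/L^+J_a$ \cite[\S3.10]{N}.
\item[(N3)] (The Fundamental Lemma.) For unramified $H$ and $a\in C_H(k')$, the trace on $\bH_a(\Ql)_\kappa$ is $|k'|^{r(a)}$ times the stable trace for $H$. The latter is $1$ if $d_H(a)\leq1$.
\end{enumerate}

\subsection{Balls}\label{ss:balls}
By Kostant's theorem there is a $\Theta$-stable space $P$ of equivariant polynomial maps $\fg_0\to\fg_0$ which evaluates isomorphically onto the centralizer of each regular element. For $u\in(t^m\cO_{F'}\otimes P)^\Theta$ with $m\geq1$, put
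\[
\mu_u(\gamma)=\gamma+u(\gamma).
\]
This is a $K$-equivariant automorphism of $\fk$, trivial at level $m$. It covers an automorphism of $C$, also denoted $\mu_u$. On a Cartan subalgebra $\alpha(u(\gamma))$ is divisible by $t\alpha(\gamma)$, so $\mu_u$ preserves $d_G$.

The map $\mu_u$ commutes with conjugation and is injective on the bounded elements of each Cartan subalgebra. So a regular semisimple $\gamma\in\fk$ has the same centralizer and affine Springer fiber as $\mu_u(\gamma)$. By smoothness of $K\times C\to\fk$, the elements $\mu_u\epsilon(a)$ and $\epsilon(\mu_ua)$ are conjugate by a rational point of $K$. Therefore
\begin{equation}\label{eq:mu}
\bH_a(\mu_u^*\cF)_\kappa\cong\bH_{\mu_ua}(\cF)_\kappa .
\end{equation}

Let $\gamma=\epsilon(a)$ with $d=d_G(a)<n$, and let $\ft_a^+$ be the lattice of bounded elements of $\textup{Lie}\,T_a$. The {\em ball} of radius $n$ around $a$ is $B=\chi(\gamma+t^n\ft_a^+)$.

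\begin{lemma}\label{l:ball}
\begin{enumerate}
\item[]
\item $B$ is an affine subspace of $C$ of level $n+d$. Its codimension is $n\rk G+d/2$, up to an error bounded in terms of $\rk G$.
\item Geometrically, $\nu^{-1}(B)$ is a finite disjoint union of balls for $H$, each mapping bijectively to $B$.
\item There is a linear map $\xi\mapsto u_\xi$ on $t^n\ft_a^+$ such that $\mu_{u_\xi}$ is trivial at level $n-d$, preserves $B$, and sends $\gamma$ to $\gamma+\xi$.
\end{enumerate}
\end{lemma}
\begin{proof}
The Jacobian of $\ft_0\to\fc_0$ at $\gamma$ has valuation $d/2$, so $d\chi(\ft^+_a)\supset t^dC$. The higher Taylor terms of $\chi(\gamma+\xi)$ are divisible by $t^{2n}$. Hensel's lemma gives $B=a+d\chi(t^n\ft_a^+)$, and (1) follows.

The preimages of $B$ are described by the sets $w(\gamma+t^n\ft^+_a)$, $w\in W$. These are disjoint because $n$ exceeds all root valuations. This gives (2).

The determinant of evaluation $P\to\ft_0$ at $\gamma$ also has valuation $d/2$. So there is a unique $u_\xi$ with $u_\xi(\gamma)=\xi$, and it is divisible by $t^{n-d}$. For $\xi'\in t^n\ft^+_a$ we have $u_\xi(\gamma+\xi')\equiv\xi\bmod t^{2n-d}$, which proves (3).
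\end{proof}

Thus we have an action map and a projection
\[
\mu,\textup{pr}:t^n\ft_a^+\times\chi^{-1}(B)\to\chi^{-1}(B).
\]
At finite level both are affine space bundles. Call a test complex $\cG$ supported on $\chi^{-1}(B)$ {\em uniform} if $\mu^*\cG\cong\textup{pr}^*\cG$. Verdier duality preserves uniformity. By \eqref{eq:mu}, the cohomology of a uniform complex is constant on $B$.

\begin{lemma}\label{l:unif}
If $\cF$ has level at most $n-d$, then $\cF|_{\chi^{-1}(B)}$ and all its simple perverse constituents are uniform.
\end{lemma}
\begin{proof}
We have $\mu^*\cF=\textup{pr}^*\cF$. Up to the same shift, both pull-backs are exact and preserve simple perverse sheaves. So for a constituent $\cG$ we get $\mu^*\cG\cong\textup{pr}^*\cG'$ for some constituent $\cG'$. Restricting to $\xi=0$ gives $\cG'\cong\cG$.
\end{proof}

\subsection{Multiplicities and standard complexes}
Let $S\subset C_H$ be a stratum. By Lem.~\ref{l:ball}, $\overline{\nu(S)}$ has finite level. Since $\nu$ has finite fibers over regular arcs, $S$ is an irreducible component of $\nu^{-1}(\overline{\nu(S)})$. Let $i$ be the inclusion of $\chi^{-1}(\overline{\nu(S)})$ in $\fk$.

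The quotient $Y_a/\Lambda$ at the generic point of $S$ spreads out, with its group action, over a finite cover of an open subset. Indeed, a bounded part of $LG/K$, depending only on $d_G(a)$ and the index of $\Lambda$, meets every $\Lambda$-orbit in $Y_a$. So for any test complex, the modules $\bH_a(-)_\kappa$ form a graded local system on a dense open subset of $S$. It has finite level by Lem.~\ref{l:unif}.

\begin{defn}\label{d:mult}
The {\em multiplicity} $m_S(\cF)$ is the semisimplification of the graded local system whose stalk at a general $a\in S$ is
\[
\textup{Im}\big(\bH_a(i^!\cF)_\kappa\to\bH_a(i^*\cF)_\kappa\big).
\]
\end{defn}

\begin{cons}
Let $S\subset C$ be a stratum and $\cL$ a pure graded local system on a smooth dense open $S^\circ\subset S$. Define $\cF(S,\cL)$ to be the $\IC$-extension of $\chi^*\cL$ from $K\cdot\epsilon(S^\circ)$.

Let $B$ be a ball around $a$, and $\kappa$ a Frobenius-invariant finite order character of $\pi_0(LT_a)$. All the elements $\gamma+\xi$ have the same stabilizer $K_\gamma\subset LT_a$, so $K\cdot\epsilon(B)\cong K/K_\gamma\times B$. The character $\kappa|_{K_\gamma}$ defines an equivariant rank one local system on the first factor. Define $\cF(B,\kappa)$ to be its $\IC$-extension. It is pure and uniform.
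\end{cons}

\section{The Hitchin fibration with coefficients}\label{s:global}

\subsection{Global models}\label{ss:model}
Choose a $\Theta$-cover $X'\to X$ of geometrically connected smooth projective curves over $k$. We require a point $x\in X(k)$ at which the completed extension is $F'/F$, and a totally split point $\infty\in X(k)$.

Such a cover exists. Take a polynomial over $k(t)$ that is close to a defining polynomial of $F'$ at $t=0$, and to a product of distinct linear factors at $t=1$. Let $k(X')$ be its splitting field and $k(X)$ the decomposition field of a place over $0$. Krasner's lemma gives the required completions, and the rational places over $1$ force geometric connectedness.

Choose a finite set $\Sigma\subset X-\{x\}$ containing $\infty$ and the other branch points. The points of $\Sigma\cup\{x\}$ are called {\em marked}. For $v\in\Sigma$ choose a ball $B_v$ for $H$ whose radius exceeds its value of $d_G$. At $\infty$ take the ball of radius $1$ around a $G$-regular element of $\ft_0(k)$. At some other totally split point of $\Sigma$, require that inertia be generated by a Coxeter element of $W_H$.

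Finally, choose an even divisor $D$ avoiding the marked points. These data form a {\em model}. We always choose $D$ last, and $O(1)$ denotes a bound independent of $D$. Sums and tensor products over points of $X$ run over geometric points, which Frobenius permutes.

Let $\cA_G$ be the space of $\Theta$-invariant sections over $X'$ of $\fc_0$ twisted by $D$. A generically regular $a\in\cA_G$ defines a torus $T_a$ over the function field, and a local system $V_a$ with fiber $V$ on an open subset $j:X^\circ\hookrightarrow X$. The {\em anisotropic locus} $\cA_G^{\textup{ani}}$ is the open set where $V_a$ has no geometric invariants. Put
\[
\cV_a=\uH^1(X_{\bar k},j_*V_a),\qquad 2g_a=\dim\cV_a .
\]
The space $\cV_a$ has weight one and is symplectic. On the anisotropic locus, the Grothendieck--Ogg--Shafarevich formula gives
\begin{equation}\label{eq:GOS}
2g_a=(2g_X-2)\rk G+\sum_vc(a_v).
\end{equation}

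Let $\cA\subset\cA_H$ be the affine subspace defined by $a_v\in B_v$ for $v\in\Sigma$. For $\deg D$ large it surjects onto jets of bounded order at $x$ and at boundedly many unmarked points. By ellipticity and the Coxeter condition, $\nu$ maps $\cA$ into $\cA^{\textup{ani}}_G$. The map $\cA_H\to\cA_G$ is finite, being homogeneous with only $0$ above $0$. It is injective on $\cA$, because two lifts that agree at $\infty$ coincide.

A point of $\cA$ is {\em transversal} if $d_H(a_v)\leq1$ at all unmarked $v$. The condition $d_H\geq2$ has codimension two in the arc space. Hence a general point with a prescribed jet at $x$ is transversal.

\subsection{The Hitchin stack}
Let $\mathbf{G}$ be the neutral component of $(\textup{Res}_{X'/X}G_0)^\Theta$. Let $\cM$ classify $\mathbf{G}$-torsors $\cE$ with $\varphi\in\uH^0(X,\Ad(\cE)(D))$ whose characteristic polynomial is anisotropic. We have maps
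\[
f:\cM\to\cA_G^{\textup{ani}},\qquad \ev:\cM\to\prod_{v\text{ marked}}[\fk_v/K_v].
\]
The next lemma is standard for reductive group schemes \cite[\S\S4.14, 6.1]{N}. We include the argument because $\mathbf{G}$ may be ramified.

\begin{lemma}\label{l:geom}
The map $f$ is proper, with finite stabilizers. At any fixed level, $\ev$ is smooth for $\deg D$ large, and $\dim\cM=\dim G\deg D+O(1)$.
\end{lemma}
\begin{proof}
The stack $\cM$ is finite over the stack of anisotropic $\Theta$-equivariant $G_0$-Higgs bundles on $X'$, so for properness we may work with those.

On a component of the normalized cameral curve, $\varphi$ determines a Borel reduction for each Weyl chamber, with a degree in $\mathbb{X}_*(T_0)$. For chambers adjacent along $\alpha$, the degrees differ by a multiple of $\alpha^\vee$ bounded by the number of zeros of $\alpha(\varphi)$. Monodromy permutes the degrees, so their barycenter is invariant, hence zero. Thus the degrees are bounded, and $\cM$ has finite type.

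Let $R$ be a discrete valuation ring, let $a\in\cA_G^{\textup{ani}}(R)$, and let $\eta$ be the generic point of the special fiber of $X_R$. A Higgs bundle on the generic fiber differs generically from $\epsilon(a)$ by a $T_a$-torsor. This torsor becomes trivial after a finite extension of $\textup{Frac}\,R$. We can then glue with $\epsilon(a)$ near $\eta$. The result extends uniquely over the remaining closed points, by purity for reductive torsors on regular surfaces.

The isomorphisms at $\eta$ between two extensions form a torsor under a torus with anisotropic special fiber. Every rational point of such a torsor is integral. So a generic isomorphism extends over $\eta$, and then everywhere. This proves properness. The stabilizers are proper and affine, hence finite.

Let $Z$ be the divisor specifying the level. The obstruction to smoothness of $\ev$ lies in $\uH^2$ of the complex $\Ad(\cE)(-Z)\to\Ad(\cE)(D-Z)$. The dual space consists of sections of $\Ad(\cE)^*\otimes\omega_X(Z-D)$ annihilated by $\varphi$. Such a section is generically semisimple. Its invariant polynomials are sections of negative line bundles, so it is zero. Riemann--Roch gives the dimension.
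\end{proof}

\subsection{The product formula}

\begin{prop}\label{p:prod}
Let $a\in\cA_G^{\textup{ani}}(k')$, and let $\cF_v$ be test complexes at the marked points. The cohomology of $\ev^*(\boxtimes\cF_v)$ on $\cM_a$ decomposes according to the characters $\kappa$ of $\mathbb{X}_*(T_0)$ fixed by geometric monodromy. The $\kappa$-part is
\[
\Wedge\cV_a\otimes\bigotimes_{v\text{ marked}}\bH_{a_v}(\cF_v)_\kappa\otimes N_a,
\qquad N_a=\bigotimes_{v\text{ unmarked}}\bH_{a_v}(\Ql)_\kappa .
\]
This is functorial in the $\cF_v$ and compatible with Frobenius.
\end{prop}
\begin{proof}
Let $v$ run over the marked points, the support of $D$ and the zeros of the discriminant. Take the connected N\'eron model of $T_a$, and replace it at these points by deep congruence subgroups. We obtain a smooth model $\cT$ with connected fibers. Since $Y_v/\Lambda_v$ has finite type, we can arrange that $L^+_v\cT$ acts trivially on $Y_v$ and on the finite level torsor over $Y_v$ used to pull back $\cF_v$. Put $Q_v=(LT_v/L_v^+\cT)_{\textup{red}}$.

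Twisting $\epsilon(a)$ by a $\cT$-torsor and gluing in lattices defines
\[
\Big[\Big(\Bun_\cT\times\prod Y_v\Big)\Big/\prod Q_v\Big]\to\cM_a,
\]
as in \cite[\S4.15]{N}. It is an equivalence on geometric points, because tori over $\bar k(X)$ have no nontrivial torsors. The coefficients pull back to $\boxtimes\cF_v$.

The group $\pi_0(\Bun_\cT)$ is the finite group of coinvariants of $\mathbb{X}_*(T_0)$. By anisotropy, $\prod Q_v^\circ$ maps with finite kernel onto the affine part of $\Bun^\circ_\cT$. The abelian quotient has first cohomology $\cV_a$, by the Kummer sequence for the N\'eron model and Poincar\'e duality. Over a finite field this quotient is isogenous to an abelian subvariety $J\subset\Bun_\cT$ \cite[\S7.4]{N}.

All $\bar k$-points of $\Bun_\cT$ are torsion, so we may shrink the lattices $\Lambda_v$ until they map to zero. Then $J\times\prod Q_v/\Lambda_v\to\Bun_\cT$ is surjective, with finite kernel $\Delta$. The source of the gluing map is therefore
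\begin{equation}\label{eq:cover}
\Big[\Big(J\times\prod Y_v/\Lambda_v\Big)\Big/\Delta\Big].
\end{equation}
It is proper, so the gluing map is a universal homeomorphism. Apply the K\"unneth formula and take $\Delta$-invariants. Connected groups act trivially on cohomology. The surviving characters of $\prod\pi_0(Q_v)$ are thus those that factor through $\pi_0(\Bun_\cT)$.
\end{proof}

\begin{lemma}\label{l:top}
For general $a\in S$, we have $\bH_a(\cF(S,\cL))_{\st}=\cL_a\otimes\cU_a$, where $\cU$ is a graded local system whose top degree part is $\Ql\tw{e_S}$ for some $e_S$. At any marked point, the top degree part of $\bH_a(\cF(B,\kappa))_\kappa$, $a\in B$, is a pure line.
\end{lemma}
\begin{proof}
Over $S^\circ$ we have $\cF(S,\cL)=\chi^*\cL\otimes\cF(S,\Ql)$, so assume $\cL=\Ql$. Since $\ev$ is smooth, the pull-back to $\cM$ is an intersection complex. So is its restriction to the fiber over a general point with germ in $S$.

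By \eqref{eq:cover}, the complex on $Y_a$ is then the $\IC$-extension of the constant sheaf on the orbit $LT_a/K_\gamma$. Its top cohomology has a basis indexed by the components of this orbit modulo $\Lambda$. These are permuted transitively, which gives the first claim. For $\cF(B,\kappa)$ the same argument shows that the top cohomology is induced from $\kappa|_{K_\gamma}$. Uniformity extends the conclusion to all of $B$.
\end{proof}

\subsection{Splitting off the abelian part}

\begin{lemma}\label{l:split}
Let $Z\subset\cA$ be irreducible and closed, and let $\cL$ be a graded local system on a dense open subset. For $a\in Z(k')$, the stalk $\IC(Z,\cL\otimes\Wedge\cV)_a$ is the tensor product of $\Wedge\cV_a$ with a graded Frobenius module.
\end{lemma}
\begin{proof}
Let $\pi$ be the finite map from the universal cameral curve over $X'$ to $X\times Z$. Put $\mathbb{V}=(\pi_*\Ql\otimes V)^{W_H\rtimes\Theta}$. On each fiber, $\mathbb{V}$ is a subsheaf of $j_*V_a$ with punctual quotient of weight zero. So the weight one part of $\uH^1(X_{\bar k},\mathbb{V}_a)$ is $\cV_a$.

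Specialization now gives a map from the constant system $\cV_a$ to $\cV$ over the generic points of the henselization of $Z$ at $a$. An invariant form on $V$ gives a pairing $\mathbb{V}\otimes\mathbb{V}\to\Ql$, so this map preserves the symplectic forms. Taking the orthogonal complement gives $\cV=\cV_a\oplus\cV'$. The stalk is thus $\Wedge\cV_a\otimes\IC(\cL\otimes\Wedge\cV')_a$.
\end{proof}

\section{The Support Theorem}\label{s:supp}

\subsection{The $\kappa$-part}
Place $\cF$ at $x$ and $\cF_v=\cF(\nu B_v,\kappa)$ at $v\in\Sigma$. On the support of $\ev^*(\cF\boxtimes\boxtimes_v\cF_v)$, the Higgs field is regular semisimple at $\infty$, with centralizer identified with $T_0$. As in \cite{Y}, the lattice $\mathbb{X}_*(T_0)$ acts by Hecke modifications at $\infty$. It preserves the coefficients. Let $\cK_G$ be the generalized $\kappa$-eigensummand of the direct image under $f$. Its stalks are given by Prop.~\ref{p:prod}.

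\begin{lemma}
The set $\nu(\cA)$ meets the support of $\cK_G$ in an open and closed subset.
\end{lemma}
\begin{proof}
Suppose the stalk at $a$ is nonzero. Then monodromy fixes $\kappa$, and by (N2) inertia at unmarked points lies in $W_H$. So monodromy defines a homomorphism to $(W\rtimes\Theta)_\kappa/W_H$, based at $\infty$ and unramified at unmarked points. This group has order prime to $p$, so there are finitely many such homomorphisms.

The points giving a fixed homomorphism form the image of a finite map from the corresponding Hitchin base, with its condition at $\infty$. These images are closed and disjoint. By Lem.~\ref{l:ball}(2), the one for $H$ splits into finitely many closed pieces, according to the choice of balls above the $\nu B_v$. One piece is $\nu(\cA)$.
\end{proof}

Define $\cK(\cF)=\nu^*\cK_G$ on $\cA$. If $\cF$ is pure, so is $\cK(\cF)$, by this lemma and Lem.~\ref{l:geom}. The decomposition theorem \cite{BBD} therefore applies. The construction works for any uniform complexes on the $\nu B_v$. Up to shift and twist, Verdier duality dualizes all coefficients and replaces $\kappa$ by $\kappa^{-1}$.

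Put $E=\bigotimes_{v\in\Sigma}\bH_{a_v}(\cF_v)_\kappa$ and $\rho=\sum_{v\notin\Sigma}r(a_v)$. Both are independent of $a\in\cA$. By Lem.~\ref{l:top}, the top degree part of $E$ is a pure line. Define the open set
\begin{equation}\label{eq:U}
U_d=\Big\{a\in\cA\ \Big|\ d_G(a_x)+\sum_{v\text{ unmarked}}\max(d_H(a_v)-1,0)\leq d\Big\}.
\end{equation}

Let $\delta'(a)=\sum_{v\text{ unmarked}}\delta_H(a_v)$. By (N1) and (N2), the top degree part of $N_a$ is a pure line in degree $2\delta'(a)+2(\rho-r(a_x))$. If a nonzero tensor product is pure, then weight minus degree is constant on each factor. With (N3) this gives the following fact:
\begin{equation}\label{eq:N}
\begin{gathered}
\text{if $a$ is transversal and $N_a$ is a factor of a nonzero pure module,}\\
\text{then }N_a\cong\Ql\tw{\rho-r(a_x)}.
\end{gathered}
\end{equation}

\subsection{Proof of Theorem A--Over a ball}
Let $B\subset C_H$ be a ball with $d_G\leq d$ and radius $n>d$. Put $U_B=U_d\cap\cA_B$, an open subset of an affine space. We take $\deg D$ large in terms of $n$, $d$ and the levels involved.

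Let $g$ be the generic value of $g_a$ on $U_B$. The sum $\sum_vd_H(a_v)$ is constant, so \eqref{eq:GOS} gives $g_a=g-\delta'(a)$. If $a$ is a general point of an irreducible closed $Z\subset U_B$, then
\begin{equation}\label{eq:delta}
\codim Z\geq\delta'(a)=g-g_a .
\end{equation}
This is the argument of \cite[\S5.7]{N}. At most $d$ unmarked points contribute to $\delta'$, and their contributions depend on jets of bounded order. The condition $\delta_H=j>0$ has codimension at least $j+1$ in the arc space \cite{GKM2}. The space $\cA_B$ surjects onto these jets, and letting each point move lowers the codimension by one.

\begin{prop}\label{p:ball}
If $\cG$ is pure and uniform on $\nu B$, then every simple summand of $\cK(\cG)|_{U_B}$ has support $U_B$.
\end{prop}
\begin{proof}
We allow arbitrary pure uniform complexes at all marked points, so that the setting is stable under duality. Let $R$ be the tensor product of their cohomologies, which is constant on $U_B$. The stalk of $\cK=\cK(\cG)$ at $a$ is $R\otimes\Wedge\cV_a\otimes N_a$. We may assume $R\neq0$.

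General stalks are pure. By \eqref{eq:N} and the Chebotarev theorem, geometrically
\[
\cK\cong R\otimes\IC(U_B,\Wedge\cV)\tw{\rho-r(B)}\ \oplus\ \cK',
\]
where $\cK'$ has smaller support. Define the {\em width} of a graded space to be its top degree minus its bottom degree, and let $s$ be the width of $R$. Let $\alpha$ and $\beta$ be the extreme degrees of a general stalk of $\cK$. Then $\beta-\alpha=s+2g$.

Since $g_a+\delta'(a)=g$, every stalk of $\cK$ has top degree $\beta$, and its dimension in that degree is independent of $a$. The local system $\Wedge^{2g}\cV$ is geometrically constant, so its $\IC$-extension is constant. The first summand thus accounts for all of degree $\beta$, and the stalks of $\cK'$ lie in degrees $<\beta$.

Suppose $\cK'\neq0$. Let $a$ be a general point of a component $Z$ of its support. Near $a$, the complex $\cK'$ is lisse on the smooth variety $Z$. The preceding bound for the Verdier dual shows that $\cK'_a$ lies in degrees $>\alpha+2\codim Z$. By \eqref{eq:delta},
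\[
\textup{width}(\cK'_a)<s+2g-2\codim Z\leq s+2g_a .
\]
On the other hand, the Poincar\'e polynomial of $R\otimes\Wedge\cV_a$ divides that of $\cK_a$. By Lem.~\ref{l:split} it also divides that of the stalk of the first summand. So it divides the nonzero Poincar\'e polynomial of $\cK'_a$, whose width is therefore at least $s+2g_a$. This is a contradiction.
\end{proof}

\subsection{Proof of Theorem A--Supports and multiplicities}\label{ss:pfA}
Choose $n>d$ so that $\cF$ has level at most $n-d$. For a ball $B$ as above, the simple constituents of $\cF|_{\chi^{-1}(\nu B)}$ are uniform by Lem.~\ref{l:unif}, and pure up to a twist. By proper base change and Prop.~\ref{p:ball}, all perverse constituents of $\cK(\cF)|_{U_B}$ have full support.

Let $Z\subset U_d$ be the support of a simple summand of $\cK(\cF)$. Let $a$ be a general point of $Z$, and $B$ the ball of radius $n$ around $a_x$. The summand restricts to a nonzero summand of $\cK(\cF)|_{U_B}$. Hence $Z\supset U_B$. Since $B$ has level $n+d$, the set $Z$ is generically a union of fibers of the jet map at $x$. That map is a surjection of affine spaces. Therefore
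\[
Z=\cA_S\cap U_d
\]
for a stratum $S$ of level $n+d$ with $d_G(S)\leq d$.

Now let $S$ be any stratum with $d_G(S)\leq d$, and take $\deg D$ large relative to its level. Let $\iota$ be the inclusion of $\cA_S$ and $a$ a general point of it. For a simple perverse sheaf whose support strictly contains $\cA_S$, the stalks of $\iota^!$ and $\iota^*$ at $a$ lie in disjoint ranges of degrees. So the summands with support $\cA_S$ have total stalk
\[
\textup{Im}\big(\uH^*(\iota^!\cK(\cF))_a\to\uH^*(\iota^*\cK(\cF))_a\big).
\]
Near $a$, the set $\cA_S$ is the preimage of $\overline{\nu(S)}$. Since $f$ is proper and $\ev$ is smooth, this map is induced by the map $i^!\cF\to i^*\cF$ of Def.~\ref{d:mult}. By the functoriality in Prop.~\ref{p:prod}, its image is, up to semisimplification,
\begin{equation}\label{eq:image}
m_S(\cF)_a\otimes E\otimes\Wedge\cV_a\otimes N_a .
\end{equation}
This module is pure. If it is nonzero, then $m_S(\cF)$ is pure and \eqref{eq:N} computes $N_a$. The Chebotarev theorem now identifies the summands with support $\cA_S$.

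The bound $n+d$ does not depend on $D$. So $m_S(\cF)=0$ unless $S$ has level $n+d$, and one sufficiently large $D$ serves for all $S$. This proves Th.~A.\qed

\section{The Endoscopic Decomposition Theorem}\label{s:endo}

We compute in the Grothendieck ring of graded Frobenius modules. A module whose top degree part is a line is not a zero divisor, so $E$ and $\Wedge\cV_a$ can be cancelled. A class over $k'$ is zero, or effective, if its restrictions to all large extensions are. To see this, use an extension of large prime degree, which keeps distinct eigenvalues distinct.

\subsection{Proof of Theorem B}
In this subsection $G=H$ and $\kappa=1$. Fix $d\geq d_H(a)$. We may assume $a\in S$, since otherwise $\bB_{S,\cL}(a)=0$ has the required property. Let $m\geq1$ bound the level of $(S,\cL)$.

We will invert Th.~A by a recursion, and must first keep the levels in it bounded. Call a pair $(S',\cL')$ {\em invariant} if $d_H(S')\leq d$ and it is preserved up to isomorphism by every $\mu_u$ with $u$ divisible by $t^m$, over the field of definition of $u$. The given pair is invariant.

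\begin{lemma}\label{l:level}
Invariant pairs have level bounded in terms of $m$ and $d$. If $(S',\cL')$ is invariant, so is each nonzero pair $(S'',m_{S''}(\cF(S',\cL')))$ with $d_H(S'')\leq d$.
\end{lemma}
\begin{proof}
By Lem.~\ref{l:ball}, on the locus $d_H\leq d$ the maps $\mu_u$ connect any two points congruent modulo $t^{m+2d}$. So on this locus $S'$ and the trace function of $\IC(S',\cL')$ have level $m+2d$. Restrict this complex along a section of the projection to that level, and pull it back. The trace function is unchanged. By Chebotarev and purity, $\cL'$ is generically a pull-back from that level.

The complex $\cF(S',\cL')$ is preserved by each $\mu_u$. By \eqref{eq:mu}, $\mu_u$ permutes its nonzero multiplicities. There are finitely many with $d_H\leq d$, by Th.~A. As $u$ ranges over a connected space containing $0$, each geometric component of each $S''$ is fixed.
\end{proof}

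Thus, in a given model, one lower bound on $\deg D$ makes Th.~A valid for all $\cF(S',\cL')$ with $(S',\cL')$ invariant. By Lem.~\ref{l:unif}, the cohomology of these complexes is constant on one neighborhood of $a$.

Let $\tilde a\in\cA(k'')$ be transversal, with germ in that neighborhood. Then $N_{\tilde a}=\Ql$ by (N1)--(N3). Let $b(S',\cL')$ be the quotient of $\IC(\cA_{S'},\cL'\otimes\Wedge\cV)_{\tilde a}$ by $\Wedge\cV_{\tilde a}$, given by Lem.~\ref{l:split}. Take stalks in Th.~A and cancel $E\otimes\Wedge\cV_{\tilde a}$. By Lem.~\ref{l:top}, for every invariant pair,
\begin{equation}\label{eq:rec}
\bH_a(\cF(S',\cL'))_{\st}=b(S',\cL'\otimes\cU)+\sum_{S''\subsetneq S'}b\big(S'',m_{S''}(\cF(S',\cL'))\big).
\end{equation}

Call a term {\em local} if it is the restriction of a class over $k'$ that is independent of the model and of $\tilde a$. We prove that $b(S',\cL')$ is local by Noetherian induction on $S'$, which is possible by Lem.~\ref{l:level}. By \eqref{eq:rec} and induction, $b(S',\cL'\otimes\cU)$ is local for every invariant $\cL'$.

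Write $\cU\tw{-e_{S'}}=\Ql\oplus\cU_-$, with $\cU_-$ in negative degrees. Then for every $J$,
\[
b(S',\cL')=\sum_{j<J}(-1)^j\,b\big(S',\cL'\otimes\cU_-^{\otimes j}\otimes\cU\big)\tw{-e_{S'}}+(-1)^J\,b\big(S',\cL'\otimes\cU_-^{\otimes J}\big).
\]
The sum is local. The degrees in the last term tend to $-\infty$ with $J$, because an $\IC$-extension raises degrees by at most $\dim\cA$. So in each degree, $b(S',\cL')$ equals the local sum once $J$ is large.

In a fixed model, points $\tilde a$ exist over all large extensions $k''$. The classes $b(S',\cL')$ are effective and have bounded degrees. Hence the local sums stabilize over $k'$, degree by degree, to an effective class with finitely many degrees. This class is $\bB_{S',\cL'}(a)$. The existence of these points also gives uniqueness.\qed

\subsection{Proof of Theorem C--The decomposition}
Return to a general pair $(G,H)$, and fix $d\geq d_G(a)$. By Th.~A, finitely many $S$ with $d_G(S)\leq d$ have $m_S(\cF)\neq0$, and strata with $d_G(S)>d$ do not contain $a$. Choose a small ball $B$ around $a$, and then a model with $\deg D$ large. It is also a model for $H$ alone.

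Let $\tilde a$ be a general point of $\cA_B$. The stalk of $\cK(\cF(\nu B,\kappa))$ at $\tilde a$ is pure and nonzero, so \eqref{eq:N} applies. Combining Prop.~\ref{p:prod}, Th.~A and Th.~B gives
\[
\bH_a(\cF)_\kappa\otimes E\otimes\Wedge\cV_{\tilde a}\tw{\rho-r(a)}\simeq
\bigoplus_S\bB_{S,m_S(\cF)}(a)\otimes E\otimes\Wedge\cV_{\tilde a}\tw{\rho-r(S)}.
\]
Cancel the common factors. Such points $\tilde a$ exist over all large extensions of $k'$, so the formula holds over $k'$.

\subsection{Proof of Theorem C--Finiteness}
Let $G$ be unramified and $m_S(\cF)\neq0$. It suffices to bound $d_G(S)$. Keep all data of the model fixed except $D$. The bounds $O(1)$ below are independent of both $S$ and $D$.

Let $g_S$ be the generic value of $g_a$ on $\cA_S$. Let $\alpha$ and $\beta$ be the extreme degrees of \eqref{eq:image}, so that $\beta-\alpha\geq2g_S$. By (N1), the degrees of $m_S(\cF)$ are at most $d_G(S)+O(1)$. Since $d_G-2r=d_H$, we get
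\[
\beta\leq d_H(S)+2g_S+2\rho+O(1).
\]
For the dual coefficients, the same bound applies to $2\dim\cM-2\dim\cA_S-\alpha$. Adding the two inequalities gives
\[
\dim\cM-\dim\cA_S-g_S-2\rho\leq d_H(S)+O(1).
\]
By Riemann--Roch and \eqref{eq:GOS}, we have, up to $O(1)$,
\begin{align*}
\dim\cM&=(|\Phi|+\rk G)\deg D,& 2\rho&=(|\Phi|-|\Phi_H|)\deg D,\\
\dim\cA_S&=(\tfrac12|\Phi_H|+\rk G)\deg D-\codim S,& 2g_S&=|\Phi_H|\deg D-d_H(S).
\end{align*}
The terms in $\deg D$ cancel, leaving $\codim S-d_H(S)/2\leq O(1)$.

By Lem.~\ref{l:ball}(1) for $H$, the left side is, up to $O(1)$, the codimension in $\ft_a^+$ of the preimage of a dense open subset of $S$. On this preimage some root of $G$ has valuation at least $d_G(S)/|\Phi|$. That is a linear condition of codimension at least $d_G(S)/|\Phi|-1$. So $d_G(S)$ is bounded.\qed

\subsection{Proof of Corollary D}
For (1), take the finite sum of standard complexes for $H$
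\[
\cF^H=\bigoplus_S\cF(S,m_S(\cF))\tw{r_0-r(S)-e_S}.
\]
By Lem.~\ref{l:top}, $m_S(\cF^H)$ contains $m_S(\cF)\tw{r_0-r(S)}$. Now apply Th.~C to $G$ and to $H$.

For (2), equality of the multiplicities gives equality in each degree, by Th.~C. Conversely, suppose they differ, and let $S$ be a maximal stratum where they do. At a general $a\in S$, the difference of the two traces is the difference of the traces of the two multiplicities. These are pure and semisimple, so by Chebotarev the difference is not identically zero.

For (3), an invariant form identifies the Cartan subalgebras of $G$ and $G^\vee$, and their representations $V$, compatibly with $W\rtimes\Theta$. It therefore identifies the spaces $\cA_S$ and the local systems $\cV$. By Th.~B the basic modules agree, and the proofs of (1) and (2) apply.\qed

\section{A sample calculation}\label{s:ex}

Let $G=\textup{SL}(2)$, and let $H$ be the norm one torus of $F(\sqrt t)$. This ramified group is not among the endoscopic groups of \cite{N} and \cite{Y}. A point of $C_H$ has the form $a=b\sqrt t$ with $b$ integral. If $n=\textup{val}(b)$, then $d_G(a)=2n+1$, $d_H(a)=0$ and $r(a)-r_0=n$. As $W_H$ is trivial, $\cV$ is constant, and $\bB_{S,\cL}(a)$ is just the stalk of $\IC(S,\cL)$. Th.~C thus says that for {\em every} pure $\cF$, the modules $\bH_a(\cF)_\kappa\tw{-n}$ are the stalks of one pure complex of finite level on $C_H$.

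We check this for the cuspidal sheaf $\cF$ on $\mathfrak{sl}_2$, the extension by zero of the nontrivial equivariant local system on the regular nilpotent orbit. The fiber $Y_a$ parametrizes lattices of fixed volume in $F(\sqrt t)$ that are stable under $b\sqrt t$. The reduction of $b\sqrt t$ is regular nilpotent on the lattices that are free over $k[\![t]\!][b\sqrt t]$, and zero on the others. The free lattices form an affine space $\mathbb{A}^n$. On it $\cF$ is constant, and $-1\in LT_a$ acts by the sign $\kappa(-1)=-1$. Hence
\[
\bH_a(\cF)_\kappa=\uH_c^*(\mathbb{A}^n,\Ql)=\Ql\tw{n}.
\]
This is the formula of Th.~C, with the single stratum $S=C_H$ and $m_S(\cF)=\Ql$.

\end{document}
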